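\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\ub}{\bar u}
\newcommand{\vb}{\bar v}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}

\title{Non-uniqueness of smooth solutions to the Prandtl equations\\ with a smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the two-dimensional Prandtl equations with a constant outer flow and a $C^\infty$ body force. We construct two different global $C^\infty$ solutions with the same force and the same initial datum, a nondecreasing shear flow. The force and both solutions are smooth up to the initial time and up to the wall. Thus the ill-posedness of these equations outside the monotone and Gevrey classes extends to uniqueness.

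The difference of the solutions travels along an infinite chain of tangential frequencies, coming from infinity. At each step it is amplified by a very small oscillating shear and passed to a much lower frequency. Key steps in the proof are the construction of the amplifier from commutators of shear flows, and a damping estimate that reduces the frequencies left behind to Gevrey~2 size.
\end{abstract}

\tableofcontents

\section{Introduction}

The Prandtl equations describe a slightly viscous fluid in the thin layer next to a wall. For $x\in\T=\R/2\pi\mathbb Z$ and $y>0$, with outer velocity $1$ and body force $F$, they read
\begin{equation}\label{Pr}
\begin{cases}
u_t+uu_x+vu_y-u_{yy}=F,\qquad v=-\int_0^yu_x\,dy',\\
u|_{y=0}=0,\qquad \lim_{y\to\infty}u=1 .
\end{cases}
\end{equation}
The term $vu_y$ loses one derivative in $x$, and there is no diffusion in $x$ to compensate for it. For this reason the Cauchy theory has been developed under two kinds of additional hypotheses.

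The first is strict monotonicity, $u_y>0$. Here local existence and uniqueness go back to Oleinik \cite{OS}. Proofs by energy methods were given by Alexandre, Wang, Xu and Yang \cite{AWXY} and by Masmoudi and Wong \cite{MW}. The second is very high regularity in $x$. The analytic theory \cite{SC,LCS} was extended to Gevrey classes in \cite{GVM}, and Dietert and G\'erard-Varet \cite{DGV} proved existence and uniqueness in the Gevrey class $2$ with no structural assumption. See \cite{LMY} for three dimensions.

Without these hypotheses, G\'erard-Varet and Dormy \cite{GVD} showed that a perturbation of frequency $k$ can grow at a rate of order $\sqrt{|k|}$. This leads to non-existence for the linearized equation and to the failure of Lipschitz dependence on the data \cite{GVN,GN}. These results do not decide the remaining requirement of well-posedness: \emph{is a smooth solution determined by its data?} The purpose of this paper is to show that, for \eqref{Pr} with a smooth force, it is not.

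\subsection{Main results}

Let $\cS$ be the space of $C^\infty$ functions on $[0,\infty)\times\T\times[0,\infty)$ which, together with all their derivatives, are $O(e^{-y/2})$, uniformly in $x$ and for bounded $t$.

\begin{theorem}\label{thm:main}
There exist a smooth nondecreasing function $U_0(y)$, a force $F\in\cS$ and two solutions $u^+,u^-\in1+\cS$ of \eqref{Pr} such that
\[
u^+(0,x,y)=u^-(0,x,y)=U_0(y),
\]
while $u^+(t)\ne u^-(t)$ along a sequence of times $t\to0$.
\end{theorem}

For $\ub\in 1+\cS$ vanishing at $y=0$, let $\vb=-\int_0^y\ub_x\,dy'$. The linearized Prandtl operator is
\begin{equation}\label{lin}
\cP w=w_t+\ub w_x+\vb w_y+\ub_xw-\ub_y\int_0^yw_x\,dy'-w_{yy}.
\end{equation}

\begin{theorem}\label{thm:lin}
There exist real functions $\ub\in1+\cS$ and $w\in\cS$, both vanishing at $y=0$, such that $\ub(0)=U_0$,
\[
\cP w=0,\qquad w(0)=0,
\]
and $w(t)\neq0$ along a sequence of times $t\to0$.
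\end{theorem}

Theorem \ref{thm:lin} implies Theorem \ref{thm:main} by a device of Golovkin \cite{Gol} (see also \cite{DM}). Let $\mathcal N(u)$ be the left-hand side of the first equation in \eqref{Pr}. Since $\mathcal N$ is quadratic, $\mathcal N(\ub+w)-\mathcal N(\ub-w)=2\cP w=0$. It suffices to take $u^\pm=\ub\pm w$ and $F=\mathcal N(u^+)$.

\subsection{Comments on Theorems \ref{thm:main} and \ref{thm:lin}}

\begin{enumerate}
\item The solutions lie just outside both uniqueness classes. The datum is monotone, but not strictly. It does not depend on $x$, and both solutions are of Gevrey class $2$ in $x$, locally uniformly in $t>0$. The Gevrey bounds are lost only as $t\to0$.

\item The branching can be reached from any datum $u_{\rm in}\in1+\cS$ that vanishes at $y=0$, for instance an analytic and strictly monotone one. Indeed, $u^\pm-U_0$ vanish to infinite order at $t=0$. One can therefore precede both solutions by a smooth path from $u_{\rm in}$ to $U_0$, and define $F$ along this path by \eqref{Pr}.

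\item The force is used in an essential way, and we do not decide uniqueness for $F=0$. Note, however, that $F$ does not appear in the equation for the difference of two solutions. Theorem \ref{thm:lin} thus rules out any uniqueness proof, forced or not, that uses only the smoothness and decay of the coefficients of that equation.
\end{enumerate}

\subsection{Comparison with earlier ill-posedness and non-uniqueness results}

The instabilities in \cite{GVD,GVN,GN} are those of a shear flow. Around a shear flow the Fourier modes in $x$ decouple, and each satisfies a well-posed parabolic equation. The linearized problem then has at most one solution, however fast the modes grow. In Theorem \ref{thm:lin} the modes have to be coupled.

Non-uniqueness with a force is known for the Euler equations, by Vishik \cite{Vis}, and for Leray solutions of the Navier--Stokes equations, by Albritton, Bru\'e and Colombo \cite{ABC}. In those works the force and the solutions are singular at $t=0$, and smooth solutions of those equations are unique. In Theorem \ref{thm:main} nothing is singular. We know of no earlier example of this kind for the Prandtl equations.

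Passing a solution through infinitely many frequencies is the classical idea of Pli\'s \cite{Pl}, De Giorgi \cite{DG} and Cohen \cite{Co}. See \cite{Me} for nonlinear systems, and \cite{CP} for a cascade towards low frequencies in the Navier--Stokes equations. In the classical examples one writes down the solution and then solves for a free coefficient. Here all coefficients come from the single real function $\ub$, and every transfer creates unwanted frequencies. Later steps may amplify these at a rate of order $\sqrt{|k|}$, so they have to be removed.

\subsection{Main tools of the proofs of Theorems \ref{thm:main} and \ref{thm:lin}}

\begin{enumerate}
\item A time-periodic shear whose period map has a simple dominant multiplier. It is built from commutators, as in geometric control theory.
\item An energy estimate for the unknown $(w/U_y)_y$ of \cite{AWXY,MW}, modified to allow $U_y$ to vanish.
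\item Enhanced dissipation by a monotone shear, through the resolvent argument of Wei \cite{Wei}. We combine it with an Agmon estimate, which is needed because the shear disappears as $y\to\infty$.
\item Solvability of \eqref{lin} in the Gevrey class $2$, based on the auxiliary function of \cite{DGV,LMY}.
\end{enumerate}
We prove all four in the form that we need.

\subsection{Heuristics on the non-uniqueness mechanism}

A mode of frequency $k$ feels a shear $U$ only through the product $kU$. A shear of size $k^{-1}(\log k)^C$ that varies on scales $(\log k)^{-C}$ is negligible in every $C^m$ norm. Still, it can multiply this mode by $\exp((\log k)^{10})$.

We then switch on a flow of frequency $k-k'$, where $k'=k^{1/10}$, and of amplitude about $\exp(-(\log k)^9)$. It is again negligible in every $C^m$ norm. It produces a mode of frequency $k'$, at a loss much smaller than the previous gain.

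Finally, we switch on a linear shear of slope $b=k^{-1/5}$. It damps frequencies of order $k$ at the rate $(kb)^{2/3}\gg\sqrt k$, and it leaves the new mode unaffected because $k'b\ll1$. Each such stage has a large net gain. Read backwards in time, the solution therefore vanishes to infinite order at $t=0$.

\subsection{Structure of the paper}

Section \ref{sec:set} fixes the notation. Section \ref{sec:det} defines $\ub$ and reduces Theorem \ref{thm:lin} to three propositions. Section \ref{sec:amp} constructs the amplifier and the converter. The propositions are proved in Sections \ref{sec:transfer}, \ref{sec:damp} and \ref{sec:gev}.

\section{Functional setting}\label{sec:set}

We work with complex solutions of \eqref{lin} and take real parts at the end. Unmarked norms are unweighted $L^2$ norms. For functions of $y>0$ we use the spaces $\cH$ and $X$ defined by
\[
\|w\|_{\cH}=\|e^{y/2}w\|,\qquad \|w\|_X=\|w\|_\cH+\|w_y\|_\cH ,
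\]
with $w(0)=0$ in $X$. For functions of $(x,y)$ these norms include the $L^2$ norm in $x$. We write $\pa^{-1}$ for the primitive that vanishes at $0$. The Neumann and Dirichlet heat semigroups on the half-line are $H_\tau$ and $H^D_\tau$, so that $\pa^{-1}H_\tau=H^D_\tau\pa^{-1}$.

If $\ub=U(t,y)$ is a shear flow, the coefficient of $e^{ijx}$ in a solution of $\cP w=S$ satisfies
\begin{equation}\label{mode}
w_t+ijUw-ijU_y\,\pa^{-1}w-w_{yy}=S,\qquad w(t,0)=0 .
\end{equation}
This is a bounded perturbation of the heat equation, so it is well posed in $X$. If $S$ vanishes near $y=0$, the vorticity $\omega=w_y$ solves
\begin{equation}\label{vort}
\omega_t+ijU\omega-ijU_{yy}\,\pa^{-2}\omega-\omega_{yy}=S_y,\qquad \omega_y(t,0)=0 .
\end{equation}

\section{A detailed statement of the main results}\label{sec:det}

Fix smooth real functions $U_0$, $Y$ and $\beta$ with the following properties.
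\begin{itemize}
\item $U_0=0$ on $[0,2]$ and $U_0'>0$ on $(2,\infty)$. Moreover, $U_0'=e^{-1/(y-2)}$ on $(2,\frac52]$ and $U_0=1-e^{-y}$ on $[3,\infty)$.
\item $Y(y)=y$ on $[0,\frac52]$ and $Y=0$ on $[3,\infty)$.
\item $\beta\in C_c^\infty(0,1)$ equals $1$ on $[\frac14,\frac12]$ and is monotone on each side of this interval.
\end{itemize}
In Section \ref{sec:amp} we construct two real functions $V,p\in C_c^\infty((0,1)\times(0,Z))$, for some $Z>0$. We extend $V$ with period $1$ in the first variable. Set
\[
L_n=10^n,\qquad k_n=2^{L_n},\qquad \ell_n=L_n^{-11},\qquad J_n=L_n^{10},\qquad \e_n=e^{-L_n^9},\qquad t_n=\sum_{i>n}(J_i+2)\ell_i^2 .
\]
\emph{Stage $n$} is the interval $[t_n,t_{n-1}]$, of length at most $2L_n^{-12}$. Within this stage we drop the index $n$ and write
\[
k'=k_{n-1}=k^{1/10},\qquad K=k-k',\qquad \tau=(t-t_n)/\ell^2,\qquad z=y/\ell .
\]
For $n\geq n_0$ we define, on stage $n$,
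\begin{equation}\label{ubar}
\ub=U_0(y)+
\begin{cases}
(k\ell^2)^{-1}V(\tau,z), & 0\le\tau\le J \quad\text{(amplification)},\\
2\e\cos(Kx)\,\pa_y[\,p(\tau-J,z)\,], & J\le\tau\le J+1\quad\text{(conversion)},\\
k^{-1/5}\beta(\tau-J-1)\,Y(y), & J+1\le\tau\le J+2\quad\text{(damping)}.
\end{cases}
\end{equation}
We put $\ub=U_0$ for $t\le0$ and for $t\ge T:=t_{n_0-1}$. On stage $n$, the $C^m$ norm of $\ub-U_0$ is at most $C_mL^{22m+22}(k^{-1/5}+\e k^m)$. This decays faster than any power of $t_n$. Hence $\ub$ is smooth, and $\ub-U_0$ vanishes to infinite order at $t=0$.

\begin{theorem}\label{thm:tech}
If $n_0$ is large enough, there exists $w\in\cS$ such that $\cP w=0$, $w|_{y=0}=0$, $w$ vanishes to infinite order at $t=0$, and $\operatorname{Re}w(t_{n-1})\ne0$ for every $n\ge n_0$.
\end{theorem}

Theorem \ref{thm:lin} follows by taking the real part. From now on $n_0$ is large, the constants $c,C>0$ do not depend on $n$ or $n_0$, and $o(1)$ refers to $n\to\infty$.

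\subsection{Description of the proof of Theorem \ref{thm:tech}}

\subsubsection{Transfer across one stage}

Section \ref{sec:amp} also provides a nonzero profile $s\in L^2(0,\infty)$ and a number $0<\delta\le\|s\|/4$.

\begin{definition}
A function $W\in X$ is an \emph{$n$-signal of amplitude} $a\in\mathbb C\setminus\{0\}$ if
\[
\|W\|_X\le e^{L_n^9}|a|\qquad\text{and}\qquad \big\|a^{-1}W_y(\ell_nz)\,\mathbf 1_{\{\ell_nz<1/2\}}-s\big\|_{L^2(dz)}\le\delta .
\]
\end{definition}

On stage $n$ consider the frequencies $j_m=k'+mK$ with $|m|\le k$. Then $j_0=k'$, $j_1=k$, and $k/2\le|j_m|\le k^2$ for $m\ne0$. The \emph{truncated system} is the projection of $\cP w=0$ onto these frequencies, for $w=\sum_{|m|\le k}w_m(t,y)e^{ij_mx}$. It is a finite linear parabolic system. Its equations are coupled only during conversion, and only for $y<Z\ell$.

\begin{proposition}\label{prop:transfer}
Solve the truncated system with $w_1(t_n)$ an $n$-signal of amplitude $a$, and $w_m(t_n)=0$ for $m\neq1$. Then $w_0(t_{n-1})$ is an $(n-1)$-signal of some amplitude $a'$, and
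\[
e^{L^{10}/2}\le|a'/a|\le e^{CL^{10}},\qquad \sup_{[t_n,t_{n-1}]}\|w_m\|_X\le e^{2L^9-|m|L}|a'| .
\]
\end{proposition}

\subsubsection{Removal of the high frequencies}

\begin{proposition}\label{prop:damp}
There is $c_1\in(0,1]$ with the following property. Let $k/2\le|j|\le k^2$, and let $t_*\ge0$ be a time before the damping phase of stage $n$. Assume that $\|w\|_X\le1$ on $[t_*,t_{n-1}]$ and that $w(t_*,y)=0$ for $y>3$. Assume also that $w$ solves \eqref{mode} with $U=\ub$ and $S=0$ for $y>3$ at all these times, and for all $y>0$ during the damping phase. Then
\[
\|w(t)\|_X\le e^{-c_1\sqrt{|j|}}\qquad\text{for } J+\tfrac74\le\tau\le J+2 .
\]
\end{proposition}

Errors of this size can be corrected. Let $\rho=c_1/4$ and $D=-i\pa_x$.

\begin{proposition}\label{prop:gev}
Assume that, at each time in $[t_*,T]$, the function $\ub$ has degree at most $K_*\ge1$ in $x$. Let $S\in L^1(t_*,T;\cH)$ be a trigonometric polynomial in $x$. Then $\cP r=S$ has a weak solution on $[t_*,T]$ with $r(t_*)=0$, $r|_{y=0}=0$ and
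\[
\sup_t\big\|e^{\rho\sqrt{|D|}/4}r\big\|_\cH\le C\int_{t_*}^T\big\|e^{\rho(\sqrt{|D|}+K_*)}S\big\|_\cH\,dt .
\]
Neither $C$ nor the required size of $n_0$ depends on $K_*$.
\end{proposition}

\subsubsection{Following the infinite chain}

\begin{proof}[Proof of Theorem \ref{thm:tech}]
Derivatives of functions in $C_c^\infty(0,\infty)$ are dense in $L^2(0,\infty)$. Fix such a function $W_*$ with $\|W_*'-s\|\le\delta$. For large $N$, the function $a_N\ell_NW_*(y/\ell_N)$ is an $N$-signal of amplitude $a_N$, supported in $y<\frac12$.

Starting from it, apply Proposition \ref{prop:transfer} on the stages $N,N-1,\dots,n_0$. This produces amplitudes $a_n$. By linearity we may choose $a_N$ so that $|a_{n_0-1}|=\exp(-L_{n_0-1}^{10}/2)$. Then, uniformly in $N$,
\begin{equation}\label{amps}
e^{-CL_n^{10}}\le|a_n|\le e^{-L_n^{10}/2},\qquad \|w_m\|_X\le e^{-L_n^9-|m|L_n}\quad\text{on stage }n .
\end{equation}
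For the last bound we used $L_{n-1}^{10}/2\ge3L_n^9$.

Proposition \ref{prop:damp} applies to each $w_m$ with $m\neq0$. For $m\ne1$, or for $n=N$, take $t_*=t_n$. For $m=1$ and $n<N$, take $t_*=t_{n+1}$, since $w_1$ continues the mode $w_0$ of stage $n+1$.

Let $\theta$ be smooth, with $\theta=1$ on $(-\infty,\frac74]$ and $\theta=0$ near $2$. On stage $n$ put
\[
w^{\rm app}=w_0e^{ij_0x}+\theta(\tau-J)\sum_{m\ne0}w_me^{ij_mx}.
\]
This function is continuous in $t\in[t_N,T]$. On stage $n$, the error $\cP w^{\rm app}$ has two parts.
\begin{itemize}
\item The truncation produces the two frequencies $k'\pm(k+1)K$. Their modulus is at most $2k^2$, and by \eqref{amps} their coefficients have $\cH$ norm at most $e^{-kL}$. We correct this part by Proposition \ref{prop:gev} with $K_*=k$.
\item The cutoff produces the frequencies $j_m$, $m\ne0$, with coefficients of norm at most $Ce^{-c_1\sqrt{|j_m|}}$ in $L^1_t\cH$. This happens after the conversion, so we correct this part with $K_*=k^{1/10}$.
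\end{itemize}
In both cases the right-hand side in Proposition \ref{prop:gev} is at most $Ce^{-c\sqrt k}$. We obtain an exact solution $w^N$ on $[t_N,T]$ such that
\begin{equation}\label{close}
\big\|e^{\rho\sqrt{|D|}/4}(w^N-w^{\rm app})\big\|_\cH\le C\sum_{i\ge n}e^{-c\sqrt{k_i}}\le Ce^{-c\sqrt{k_n}}\qquad\text{on stage }n .
\end{equation}

By \eqref{amps} and \eqref{close}, $\|\pa_x^mw^N(t)\|_\cH\le C_{m,q}t^q$ for all $m$ and $q$, uniformly in $N$. The energy inequality for the heat equation then bounds every $\pa_x^mw^N$ in $L^2_tX$, and the equation gives weak equicontinuity in time. A subsequence therefore converges, weakly at each time, to a solution $w$ with the same bounds. Extend it by zero to $t<0$.

The function $w$ solves the Dirichlet heat equation with a right-hand side that involves one derivative in $y$, derivatives in $x$, and smooth coefficients. All derivatives in $x$ are already controlled, and there are no compatibility conditions since $w=0$ for $t<0$. Repeated use of $L^2$ parabolic regularity in $(t,y)$, with the weight $e^{y/2}$, shows that all derivatives of $w$ are continuous and $O(e^{-y/2})$ for $t\le T$. In particular, $w$ vanishes to infinite order at $t=0$.

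At $t=t_{n-1}$ we have $w^{\rm app}=We^{ik'x}$, where $W$ is an $(n-1)$-signal. Since $\delta\le\|s\|/4$, an integration by parts gives
\[
\Big|\int W(y)\,\overline{W_*''(y/\ell_{n-1})}\,dy\Big|\ge c\,\ell_{n-1}^2|a_{n-1}|\ge e^{-CL_n^{10}} .
\]
This is much larger than the error in \eqref{close}. Hence the coefficient of $e^{ik'x}$ in $\operatorname{Re}w^N(t_{n-1})$, tested against this fixed function, stays away from zero as $N\to\infty$. Thus $\operatorname{Re}w(t_{n-1})\ne0$.

It remains to continue $w$ to $t\geq T$, where $\ub=U_0$. By \eqref{close}, smoothness and interpolation, the $j$-th Fourier coefficient of $w(T)$ is $O(e^{-c\sqrt{|j|}})$ in $X$. By Lemma \ref{lem:energy} below, for large $|j|$ it grows by at most $\exp(C(1+t)\log^7|j|)$ afterwards. All derivatives in $x$ thus stay bounded on bounded time intervals, and parabolic regularity gives $w\in\cS$.
\end{proof}

\section{The amplifier and the converter}\label{sec:amp}

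For real $W\in C_c^\infty(0,\infty)$, the operator
\[
B_Wf=-iWf+iW''\pa^{-2}f=\pa_z\big(-iW\pa^{-1}f+iW'\pa^{-2}f\big)
\]
is bounded on $L^2(0,\infty)$ and on $H^1(0,\infty)$. During amplification, equation \eqref{vort} with $j=k$ and $y<2$ becomes
\begin{equation}\label{model}
\omega_\tau=\omega_{zz}+B_{V(\tau)}\omega,\qquad \omega_z(\tau,0)=0 .
\end{equation}
Let $\mathsf M$ be the time-one map of \eqref{model} on $L^2(0,\infty)$. The conversion will be described by
\begin{equation}\label{conv}
\mathsf Cf=\int_0^1H_{2-\tau}\,\pa_z\big[\,p\,H_\tau f-p_{zz}\,\pa^{-2}H_\tau f\,\big]d\tau ,
\end{equation}
and the change of scale from $\ell_n$ to $\ell_{n-1}$ by $\mathsf Df(z)=f(10^{11}z)$. Both operators are bounded on $L^2$.

\begin{proposition}\label{prop:amp}
There exist $V$, $p$, a number $\mu$ with $|\mu|\ge2$, a vector $e_*\in L^2$ and a bounded functional $\varphi_*$ such that
\begin{equation}\label{floq}
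\|\mu^{-J}\mathsf M^Jf-\varphi_*(f)e_*\|\le C2^{-J}\|f\|\quad\text{for all }J\ge0,\qquad \nu:=\varphi_*(\mathsf D\mathsf Ce_*)\ne0 .
\end{equation}
\end{proposition}

We then set $s=\nu^{-1}\mathsf D\mathsf Ce_*$, so that $\varphi_*(s)=1$, and $\delta=\min\{\|s\|/4,\,1/(2\|\varphi_*\|)\}$.

\begin{proof}
\emph{Step 1: a commutator of rank one.} Take real functions $V_1\in C_c^\infty(3,4)$ and $V_2\in C_c^\infty(1,2)$, and write $B_i=B_{V_i}$. Since $B_1f$ vanishes on $[0,3]$, we have $B_2B_1=0$. For $z\geq2$ we have $B_2f=0$ and, integrating by parts, $\pa^{-2}B_2f=-2i\int V_2\,\pa^{-1}f$. Therefore
\[
\mathsf Rf:=[B_1,B_2]f=2V_1''\int V_2\,\pa^{-1}f\,dz,\qquad \mathsf R^2=0 .
\]
We can write $H_{1/2}\mathsf RH_{1/2}f=\varphi_0(f)e_0$, where
\[
e_0=2H_{1/2}V_1'',\qquad \varphi_0(f)=\int V_2\,\pa^{-1}H_{1/2}f\,dz,\qquad \varphi_0(e_0)=2\int V_2\,H_1^DV_1'\,dz .
\]
Fix $V_1\ne0$. The function $H_1^DV_1'$ is analytic and not identically zero, so we can fix $V_2$ with $\varphi_0(e_0)=1$.

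\emph{Step 2: choice of $p$.} Put
\[
\Psi(\tau)=\pa^{-2}H_\tau e_0,\qquad \Theta(\tau)=H^D_{2-\tau}\Theta_0,\qquad \Theta_0(z)=10^{-22}\,(H^D_{1/2}V_2)(10^{-11}z).
\]
Since $H^D_\tau$ is symmetric,
\[
\varphi_0(\mathsf D\mathsf Ce_0)=\iint\Theta\,(p\Psi_{zz}-p_{zz}\Psi)\,dz\,d\tau=-\iint p\,(\Theta_{zz}\Psi+2\Theta_z\Psi_z)\,dz\,d\tau .
\]
Suppose that this vanishes for all real $p\in C_c^\infty((0,1)\times(0,\infty))$. Then $(\Theta_z\Psi^2)_z=0$. As $\Psi(\tau,0)=0$, it follows that $\Theta_z\Psi^2=0$. This is impossible, because $\Theta_z$ and $\Psi$ are nonzero analytic functions of $z$. We fix $p$ with $\varphi_0(\mathsf D\mathsf Ce_0)\ne0$.

\emph{Step 3: choice of $V$.} Let $\gamma>0$ be large. For $h=\sqrt{\gamma/q}$,
\[
\big(e^{hB_1}e^{hB_2}e^{-hB_1}e^{-hB_2}\big)^q=\big(I+h^2\mathsf R+O(h^3)\big)^q\longrightarrow e^{\gamma\mathsf R}=I+\gamma\mathsf R
\]
in operator norm as $q\to\infty$. Fix $q$ so that the error is at most $1$. The product consists of $4q$ factors of the form $e^{B_W}$.

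Let $\chi\in C_c^\infty(0,1)$ have integral $1$. We realize these factors by consecutive pulses $V=\vartheta^{-1}\chi((\tau-\tau_i)/\vartheta)W(z)$ of length $\vartheta$, starting at $\tau=\frac12$. At all other times in $[0,1]$ we set $V=0$. During the pulses, compare a solution $\omega$ of \eqref{model} with the solution of $f_\tau=B_{V(\tau)}f$, $f(\frac12)=\omega(\frac12)$. The latter realizes the product exactly, and $\|f\|_{H^1}\le C_\gamma\|\omega(0)\|$ uniformly in $\vartheta$. Moreover,
\[
\frac d{d\tau}\|\omega-f\|^2\le C_\gamma\vartheta^{-1}\|\omega-f\|^2+\|f_z\|^2 .
\]
After the time $4q\vartheta$ this gives $\|\omega-f\|\le C_\gamma\vartheta^{1/2}\|\omega(0)\|$. For small $\vartheta$ we thus have $\|\mathsf M-H_{1/2}(I+\gamma\mathsf R)H_{1/2}\|\le2$.

\emph{Step 4: conclusion.} The operator $\gamma^{-1}\mathsf M$ lies within $3/\gamma$ of the rank-one projection $f\mapsto\varphi_0(f)e_0$. By continuity of Riesz projections, for large $\gamma$ the map $\mathsf M$ has a simple eigenvalue $\mu$ with $\mu/\gamma$ close to $1$, and the rest of its spectrum lies in the disc of radius $|\mu|/4$. The associated projection is $f\mapsto\varphi_*(f)e_*$, with $e_*\to e_0$ and $\varphi_*\to\varphi_0$ as $\gamma\to\infty$. By Step 2, both claims in \eqref{floq} hold once $\gamma$ is large.
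\end{proof}

\section{Transfer of the signal}\label{sec:transfer}

We first prove two estimates that allow us to replace the true equation by the model equations near the wall.

\subsection{An energy estimate for degenerate monotone shears}

\begin{lemma}\label{lem:energy}
Let $|j|$ be large and $U=U_0+b(t)Y$, where $b\ge0$ is small and has at most two intervals of monotonicity. Let $S$ be supported in a compact subset of $\{0<y<2\}$. Then solutions of \eqref{mode} satisfy
\begin{equation}\label{en}
\|w(t)\|_X\le\exp\big(C(1+t-t_*)\log^7|j|\big)\big(\|w(t_*)\|_X+\|S\|_{L^2((t_*,t)\times(0,2))}\big).
\end{equation}
For $j=k_n$, $S=0$, and the shear \eqref{ubar} of the amplification phase, we have $\|w(t)\|_X\le e^{CJ_n}\|w(t_n)\|_X$ during that phase.
\end{lemma}

\begin{proof}
Put $\eta=b+1/|j|$ and $\Omega=U_0'+\eta Y'=U_y+Y'/|j|$. This function is positive. It equals $\eta$ on $[0,2]$ and $e^{-y}$ on $[3,\infty)$. The explicit form of $U_0'$ near $y=2$ gives
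\[
|\pa_y^i\Omega|\le C(\log|j|)^{2i}\,\Omega\quad(i\le3),\qquad c\eta\le\Omega(y')\le C\Omega(y)\quad(y'\le y\le3).
\]
Define
\[
h=w/\Omega,\qquad g=h_y,\qquad \alpha=\Omega_y/\Omega,\qquad \mathfrak m=(\Omega_t-\Omega_{yy})/\Omega .
\]
For $y\ge3$ we have $g=e^y(w_y+w)$. Consequently,
\begin{equation}\label{equiv}
c\|w\|_X\le\|e^{-y/2}g\|\le C|j|^2\|w\|_X .
\end{equation}

Divide \eqref{mode} by $\Omega$ and differentiate in $y$. The two terms $\pm ijU_yh$ cancel, and we obtain
\begin{equation}\label{geq}
g_t+ijUg-g_{yy}=2(\alpha g)_y+\cR g+(S/\Omega)_y,\qquad g_y(t,0)=0,
\end{equation}
where
\[
\cR g=-(\mathfrak mh)_y-i\operatorname{sgn}(j)\,(Y'/\Omega)_y\,\pa^{-1}(\Omega h),\qquad h=\pa^{-1}g .
\]
For $y\ge3$ we have $\cR g=g$. For $y\le3$, the value of $\cR g$ depends only on $g|_{(0,3)}$, and $|\pa^{-1}(\Omega h)|\le C\Omega\|g\|_{L^2(0,3)}$. Hence
\begin{equation}\label{coef}
|\alpha|\le C\log^2|j|,\qquad \|\cR g\|_{L^2(0,3)}\le C\log^6|j|\,\Big(1+\frac{|b'|}{\eta}\Big)\|g\|_{L^2(0,3)} .
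\end{equation}
Multiplying \eqref{geq} by $e^{-y}\bar g$ and taking real parts, we get
\[
\frac d{dt}\|e^{-y/2}g\|^2\le C\log^6|j|\,\Big(1+\frac{|b'|}\eta\Big)\|e^{-y/2}g\|^2+C|j|^2\|S\|^2 .
\]
Since $\int|b'|/\eta\,dt\le C\log|j|$, this proves \eqref{en}.

For the last claim take $b=0$. Then $g=kw_y$ on $[0,2]$. By \eqref{vort}, the oscillating shear adds to \eqref{geq} an operator on $L^2(0,Z\ell)$ of norm at most $C\ell^{-2}$. It acts during a time $J\ell^2$, and $\log^7k\le J$.
\end{proof}

\subsection{Locality near the wall}

\begin{lemma}\label{lem:local}
Let $d\in\{\frac14,\frac12,2\}$. On a subinterval of stage $n$, let $\omega$ have zero initial value on $(0,d)$ and solve
\[
\omega_t+iq\omega-\omega_{yy}=\ell^{-2}\mathcal B(t)\omega\quad\text{for }0<y<d,\qquad \omega_y(t,0)=0 .
\]
Here $q$ is real, and $\mathcal B(t)$ is an operator on $L^2(0,Z\ell)$ of norm at most $C$, extended by zero. Then
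\[
\sup_t\|\omega\|_{L^2(0,d/2)}\le e^{-cL^{12}}\sup_t\|\omega\|_{L^2(0,d)} .
\]
\end{lemma}

\begin{proof}
Let $\Delta=2L^{-12}$ and $\kappa=d/(16\Delta)$. Take a cutoff $\chi$ with $\chi=1$ on $[0,\frac{3d}4]$ and $\chi=0$ near $d$. The weight $\varrho=\chi e^{-\kappa(y-d/2)_+}$ equals $1$ on $(0,Z\ell)$. Therefore
\[
\frac d{dt}\|\varrho\omega\|^2\le2\|\varrho'\omega\|^2+C\ell^{-2}\|\varrho\omega\|^2\le(4\kappa^2+C\ell^{-2})\|\varrho\omega\|^2+Ce^{-\kappa d/2}\|\omega\|_{L^2(0,d)}^2 .
\]
We conclude by Gronwall's lemma, since $(4\kappa^2+C\ell^{-2})\Delta-\kappa d/2=-d^2/(64\Delta)+O(L^{10})$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:transfer}}

Let $E=e^{L^8}$. On stage $n$, this number exceeds the factor in \eqref{en}, and also any fixed power of $k$.

\emph{Amplification.} In this phase only $w_1$ is nonzero. Let $\omega$ solve \eqref{model} with the datum
\[
f(z)=a^{-1}\pa_yw_1(t_n,\ell z)\,\mathbf 1_{\{\ell z<1/2\}} .
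\]
The choice of $\delta$ gives $|\varphi_*(f)-1|\le\frac12$. Put $A=a\mu^J\varphi_*(f)$, so that
\begin{equation}\label{A}
2^{J-1}|a|\le|A|\le e^{CJ}|a| .
\end{equation}
By Lemma \ref{lem:energy}, $\|w_1\|_X\le e^{CJ}|a|$. Apply Lemma \ref{lem:local}, with $d=\frac12$, to $\pa_yw_1-a\omega$. Since $L^{12}\gg J$, we get $\pa_yw_1=a\omega+o(|a|)$ in $L^2(dz)$ on $\{y<\frac14\}$. Together with \eqref{floq}, this gives
\begin{equation}\label{after}
\pa_yw_1=A\,(e_*+o(1))\quad\text{in }L^2(dz)\text{ on }\{y<\tfrac14\},\ \text{at }\tau=J .
\end{equation}
It also gives $\|\pa_yw_1\|_{L^2(0,Z\ell)}\le C|A|$ throughout the phase. The terms of \eqref{mode} that contain $V$ can thus be regarded as a source of norm at most $C\ell^{-1}|A|$. As $\|w_1(t_n)\|_X\le e^{L^9}|a|\le|A|$, estimate \eqref{en} yields $\|w_1\|_X\le E^2|A|$ for $0\le\tau\le J$.

\emph{Sizes during conversion and damping.} Let $N_m$ be the supremum of $\|w_m\|_X$ over $J\le\tau\le J+2$. Each $w_m$ solves \eqref{mode} with a shear as in Lemma \ref{lem:energy}. Its source is supported in $(0,Z\ell)$ and has norm at most $\e k^3(N_{m-1}+N_{m+1})$. Hence
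\[
N_m\le E^3|A|\,\mathbf 1_{\{m=1\}}+\e E^2(N_{m-1}+N_{m+1}),
\]
where $N_{\pm(k+1)}=0$. Taking the maximum of $(4\e E^2)^{-|m-1|}N_m$, we find
\begin{equation}\label{Nm}
N_m\le2E^3|A|\,(4\e E^2)^{|m-1|} .
\end{equation}
Note that $\e E^C=o(1)$ for every fixed $C$.

\emph{The new mode.} During conversion, the source of $w_1$ is $O(\e^2E^C|A|)$. Compare $\pa_yw_1$ with the solution of the Neumann heat equation that has the same source and the same datum on $y<\frac14$, the datum being zero elsewhere. By \eqref{after} and Lemma \ref{lem:local} with $d=\frac14$,
\[
\pa_yw_1=A\,(H_{\tau-J}e_*+o(1))\quad\text{in }L^2(0<z<Z),
\]
uniformly during the phase.

Write $P(t,y)=p(\tau-J,z)$. By \eqref{lin} and \eqref{ubar}, the contribution of $w_1$ to the source of $w_0$ is
\[
-i\e\big(k'P_yw_1+KP\,\pa_yw_1-kP_{yy}\,\pa^{-1}w_1\big)=-i\e kA\big(p\,H_{\tau-J}e_*-p_{zz}\,\pa_z^{-2}H_{\tau-J}e_*+o(1)\big)
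\]
in $L^2(dz)$. By \eqref{Nm}, the contribution of $w_{-1}$ can be included in the $o(1)$.

During damping, equation \eqref{vort} for $w_0$ on $y<2$ is the heat equation with the extra term $ik'k^{-1/5}\beta y\,\omega$. Its coefficient is $O(k^{-1/10})$, and we extend it to $y>2$ with the same bound. Let $\tilde\omega$ solve the resulting problem on the half-line over both phases, with zero datum. Duhamel's formula and \eqref{conv} give
\[
\tilde\omega=-i\e k\ell A\,(\mathsf Ce_*+o(1))\quad\text{in }L^2(dz),\ \text{at }\tau=J+2 .
\]
By Lemma \ref{lem:local} with $d=2$, the same formula holds for $\pa_yw_0$ on $y<1$.

Set $a'=-i\e k\ell\nu A$. In the variable $y/\ell_{n-1}$ we have shown that $\pa_yw_0(t_{n-1})=a'(s+o(1))$ in $L^2$ on $\{y<1\}$. By \eqref{Nm}, also $\|w_0\|_X\le E^6|a'|\le e^{L_{n-1}^9}|a'|$. Thus $w_0(t_{n-1})$ is an $(n-1)$-signal of amplitude $a'$. The two bounds in the proposition follow from \eqref{A}, \eqref{Nm} and $\e|A|\le|a'|\le|A|$. \qed

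\section{Damping of the high frequencies}\label{sec:damp}

A bounded shear cannot damp uniformly as $y\to\infty$. We first show that the solution hardly reaches that region. For $y>3$ we have $U_0''=-U_0'$. Adding \eqref{mode} and \eqref{vort}, we see that $G=w_y+w$ solves the local equation
\begin{equation}\label{G}
G_t+ijU_0G-G_{yy}=0,\qquad y>3 .
\end{equation}

\subsection{The outer region}

\begin{lemma}\label{lem:agmon}
Let $G$ solve \eqref{G} on a time interval of length at most $1$, with zero initial value and $\|e^{y/2}G\|_{L^2(3,\infty)}\le1$. Then $\|e^{y/2}G\|_{L^2(5,\infty)}\le Ce^{-c\sqrt{|j|}}$ on this interval.
\end{lemma}

\begin{proof}
We may assume that the interval starts at $t=0$. Take $\chi$ with $\chi=0$ near $(-\infty,3]$ and $\chi=1$ on $[\frac72,\infty)$. On the whole line, $f=\chi G$ solves \eqref{G} with the source $Q=\chi''G-2(\chi'G)_y$. This source is bounded in $H^{-1}$ and supported in $[3,\frac72]$. Continue $f$ to all later times with $Q=0$, and take the Laplace transform at $1+i\sigma$:
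\[
(1+iq)\hat f-\hat f''=\hat Q,\qquad q=\sigma+jU_0 .
\]

For each $\sigma$, we have $|q|\ge c|j|$ on at least one of the intervals $[\frac72,\frac{15}4]$ and $[\frac{17}4,\frac92]$. Call it $I$. Let $\kappa>0$ be small. Let $\phi$ vanish to the left of $I$, with $\phi'=\kappa\sqrt{|j|}$ on the middle half of $I$ and $\phi'=0$ elsewhere. Then $h=e^\phi\hat f$ solves
\[
(1+iq)h-(\pa_y-\phi')^2h=\hat Q .
\]
Testing with $h$ and taking the real part, we get
\[
\|h\|_{H^1}^2\le\|\phi'h\|^2+\|\hat Q\|_{H^{-1}}\|h\|_{H^1}.
\]
Let $\zeta\ge0$ be a cutoff supported in $I$ and equal to $1$ on its middle half. Testing with $\zeta h$ and taking the imaginary part, we get
\[
c|j|\int\zeta|h|^2\le C\big(\|h\|+\|\phi'h\|\big)\|h'\| .
\]
For small $\kappa$ it follows that $\|\phi'h\|^2\le\frac12\|h\|_{H^1}^2$, and so $\|h\|_{H^1}\le2\|\hat Q\|_{H^{-1}}$.

For $y\ge\frac92$ we have $\phi=\kappa\sqrt{|j|}/8$, whatever the value of $\sigma$. By Plancherel's theorem, the $L^2_{t,y}$ norm of $G$ on $\{y>\frac92\}$ is at most $Ce^{-c\sqrt{|j|}}$. To conclude, apply the energy inequality for \eqref{G} with the weight $e^{y/2}$ and a cutoff whose derivative is supported in $(\frac92,5)$.
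\end{proof}

\subsection{The inner region}

The next lemma is a version of the resolvent estimate in \cite{Wei}.

\begin{lemma}\label{lem:res}
Let $0<d<1$, and let $q\in C^1[0,6]$ be real with $|q'|\ge cd^{-3}$. Suppose that $f\in H^1(0,6)$ satisfies
\[
\int_0^6(f'\bar h'+iqf\bar h)=\int_0^6(Q_0\bar h-Q_1\bar h')\qquad\text{for all }h\in H^1(0,6).
\]
Then $d^{-1}\|f\|+\|f'\|\le C(d\|Q_0\|+\|Q_1\|)$.
\end{lemma}

\begin{proof}
Let $N=d^{-1}\|f\|+\|f'\|$ and $M=d\|Q_0\|+\|Q_1\|$. The choice $h=f$ gives $\|f'\|^2\le MN$. Let $y_0$ minimize $|q|$. Take $h=f\operatorname{sgn}(q)\min\{1,|y-y_0|/d\}$ and consider imaginary parts. We obtain
\[
cd^{-2}\int_{|y-y_0|>d}|f|^2\le d^{-1}\|f\|\|f'\|+CMN .
\]
Moreover, $\|f\|^2\le C\int_{|y-y_0|>d}|f|^2+Cd^2\|f'\|^2$. Thus $N^2\le C(MN+N\sqrt{MN})$, which gives $N\le CM$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:damp}]
For $J+\frac54\le\tau\le J+\frac32$, the shear is $U=U_0+bY$ with the constant $b=k^{-1/5}$. In particular, $U_y\ge cb$ on $[0,6]$. Put $d=(|j|b)^{-1/3}$, so that $d^{-2}\ge c|j|^{8/15}$.

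Let $g$ be as in Lemma \ref{lem:energy}. Let $f=\chi g$, where $\chi=1$ on $[0,5]$ and $\chi=0$ near $6$. Recall that $g=e^yG$ for $y\ge3$. By \eqref{geq} and Lemma \ref{lem:agmon},
\begin{equation}\label{feq}
f_t+ijUf-f_{yy}=2(\alpha f)_y+\cR f+Q_0+\pa_yQ_1,\qquad \|Q_0\|+\|Q_1\|\le\Upsilon:=Ce^{-c\sqrt{|j|}} .
\end{equation}
The boundary conditions are of Neumann type, and $\alpha f$ and $Q_1$ vanish near both endpoints.

Let $\psi(t)$ be a cutoff supported in this time interval. Take the Fourier transform in $t$ of the equation for $\psi f$, and apply Lemma \ref{lem:res} with $q=\sigma+jU$. By \eqref{coef}, the terms with $\alpha$ and $\cR$ are absorbed in the left-hand side. Therefore
\[
\|\psi f\|_{L^2_{t,y}}\le Cd^2\|\psi'f\|_{L^2_{t,y}}+C\Upsilon\|\psi\|_{L^2_t} .
\]

Fix a large constant $R$ and consider a subinterval $[t',t'+Rd^2]$. For any $t''\le t$ in it, the energy inequality for \eqref{feq} gives $\|f(t)\|\le2\|f(t'')\|+C\Upsilon$. Choose $\psi$ supported in the subinterval, equal to $1$ on its middle half, with $|\psi'|\le C/(Rd^2)$. The last display then provides a time $t''$ at which $\|f(t'')\|\le CR^{-1}\|f(t')\|+C\Upsilon$. For $R$ large enough,
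\[
\|f(t'+Rd^2)\|\le\tfrac12\|f(t')\|+C\Upsilon .
\]

The number of available subintervals is at least $c\ell^2|j|^{8/15}$, which is much larger than $\sqrt{|j|}$. Initially $\|f\|\le C|j|^2$, by \eqref{equiv}. Hence $\|f\|\le Ce^{-c\sqrt{|j|}}$ at $\tau=J+\frac32$. By Lemma \ref{lem:agmon} and \eqref{equiv}, the same bound holds for $\|w\|_X$. By \eqref{en}, it persists until the end of the stage, with a smaller $c$.
\end{proof}

\section{Solvability in the Gevrey class $2$}\label{sec:gev}

In this section we prove Proposition \ref{prop:gev}. Let $\cT=\pa_t+\ub\pa_x+\vb\pa_y-\pa_y^2$. As in \cite{DGV,LMY}, we look for the stream function of $r$ in the form $\cT\Phi$. With $\Phi=\pa^{-1}\xi$, consider the system
\begin{equation}\label{sys}
\begin{aligned}
(\cT-\ub_x)\xi&=\lambda, & \xi_y|_{y=0}&=0,\\
(\cT+\ub_x)\lambda&=S+2\ub_{yy}\xi_x+\ub_y\vb_x\xi-(\cT\ub_y)\Phi_x,\qquad & \lambda|_{y=0}&=0,
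\end{aligned}
\end{equation}
with zero data at $t_*$. We claim that $r=\lambda+\ub_y\Phi_x$ solves $\cP r=S$.

Indeed, $\cT\Phi$ vanishes at $y=0$, and $\pa_y\cT\Phi=(\cT-\ub_x)\xi+\ub_y\Phi_x=r$. Thus $\cP r=(\cT+\ub_x)r-\ub_y\pa_x\cT\Phi$. The claim follows from the two identities
\begin{align*}
\pa_x\cT\Phi&=\cT\Phi_x+\ub_x\Phi_x+\vb_x\xi,\\
(\cT+\ub_x)(\ub_y\Phi_x)&=\ub_y(\cT\Phi_x+\ub_x\Phi_x)+(\cT\ub_y)\Phi_x-2\ub_{yy}\xi_x .
\end{align*}

We now estimate the solutions of \eqref{sys}. The functions
\[
\ub,\quad \vb,\quad \ub_x,\quad \ub_{yy},\quad \ub_y\vb_x,\quad e^y\ub_y,\quad e^y\cT\ub_y
\]
have degree at most $2K_*$ in $x$. By \eqref{ubar}, the Fourier coefficients $f_l$ of each of them satisfy $\sum_l(1+|l|)\|f_l(t)\|_{L^\infty_y}\le C$, uniformly in $t$ and $n_0$. Introduce the Fourier multipliers
\[
\Lambda(j)=(|j|+K_*^2)^{1/2},\qquad M(t,j)=\exp\big((\rho-C_0(t-t_*))\Lambda(j)\big),
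\]
and assume that $C_0T\le\rho/2$. For $|l|\le2K_*$ we have $|\Lambda(j+l)-\Lambda(j)|\le|l|/\Lambda(j)\le2$. Hence the ratios $M(j+l)/M(j)$ and $\Lambda(j+l)/\Lambda(j)$ are bounded, and they differ from $1$ by at most $C|l|/\Lambda(j)$. Define
\[
\mathcal E=\|M\lambda\|_\cH^2+\|\Lambda M\xi\|_\cH^2,\qquad \mathcal D=\|\Lambda^{1/2}M\lambda\|_\cH^2+\|\Lambda^{3/2}M\xi\|_\cH^2 .
\]
The terms of $\mathcal E'$ are estimated as follows.
\begin{itemize}
\item After an integration by parts in $x$, the terms with $\ub\pa_x$ reduce to commutators and to multiplication by $\ub_x$. They are bounded by $C\mathcal D$, since $|j|/\Lambda(j)\le\Lambda(j)$.
\item The diffusion produces no boundary terms. It absorbs the terms with $\vb\pa_y$, and those coming from the weight $e^y$, at the cost of $C\mathcal E$.
\item All the remaining terms, except the one with $S$, are bounded by $C\mathcal D$. Here we use $|j|\le\Lambda(j)^2$ and $\|e^{-y}\pa^{-1}f\|_\cH\le\|f\|_\cH$.
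\end{itemize}
We arrive at
\[
\mathcal E'+2C_0\mathcal D\le C\mathcal D+2\mathcal E^{1/2}\|MS\|_\cH ,
\]
with $C$ independent of $K_*$, $C_0$ and $n_0$. Take $C_0=C$, and then $n_0$ so large that $C_0T\le\rho/2$. This gives $\mathcal E^{1/2}\le\int\|MS\|_\cH\,dt$.

The same estimate holds for the Fourier truncations of \eqref{sys} in $x$, which are well-posed parabolic systems. A weak limit of their solutions solves \eqref{sys}. Finally,
\[
e^{\rho\sqrt{|j|}/2}\le M(t,j)\le e^{\rho(\sqrt{|j|}+K_*)},
\]
and passing from $(\lambda,\xi)$ to $r$ costs one derivative in $x$. This proves Proposition \ref{prop:gev}, and completes the proof of Theorems \ref{thm:tech}, \ref{thm:lin} and \ref{thm:main}. \qed

\end{document}
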